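\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newtheorem{cnd}{Condition}

\title{On Arnold diffusion in infinitely many modes near a homoclinic loop of a nonlinear wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the wave equation $u_{tt}-\Delta u+u^5=\mu u^3$ on the sphere $S^2$ or $S^3$. Its zero solution is a degenerate saddle-center with infinitely many elliptic directions, and has a spatially homogeneous homoclinic loop. For every small $\mu>0$ we construct smooth solutions which converge to the loop, and whose directions of approach are dense in the unit sphere of the infinite-dimensional center space of axisymmetric waves. The high Sobolev norms of the same solutions tend to infinity like a power of time. The motion is driven by the scattering matrix of the loop and by its first nonlinear correction.
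\end{abstract}

\section{Introduction}

\subsection{Outline}
In this article we follow, for infinite time, solutions of a Hamiltonian partial differential equation which remain near a homoclinic loop. The equilibrium has one saddle degree of freedom and infinitely many elliptic ones. We ask how far repeated trips along the loop can redistribute energy among the elliptic modes. For an explicit wave equation, we find that a single smooth solution can come arbitrarily close to every distribution of relative amplitudes and phases.

With one elliptic degree of freedom, Lerman \cite{Lerman} showed that a loop to a saddle-center generically produces chaotic dynamics; see also \cite{MHO}. With several, homoclinic orbits to invariant tori were found near integrable systems in \cite{KLDG}, and Yagasaki \cite{Yagasaki} obtained heteroclinic chains of tori when the loop lies in an invariant plane. Our starting point is the paper of Giles, Lamb and Turaev \cite{GLT}. For a general non-degenerate loop, they showed that the orbits homoclinic to the center manifold are governed by the quadratic form
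\begin{equation}\label{g}
\mathfrak g(b)=E(\sigma b)-E(b),
\end{equation}
where $\sigma$ is the scattering matrix and $E$ is the quadratic energy on the center space. They suggested that this should lead to diffusion in the sense of Arnold \cite{Arnold} in systems far from integrable. In finite dimensions there are now general mechanisms for drift and transitivity along homoclinic channels \cite{Moeckel,GT,GLS,Paradela}, and shadowing results near a saddle-center-center \cite{ADGR}.

Much less is known about such loops in partial differential equations. Orbits homoclinic to the center manifold are constructed in \cite{SZ,GJT1}. In \cite{GJT2}, solutions of a Klein--Gordon equation are followed for a time of order $(\log\eta)^2$ near periodic orbits at distance $\eta$ from the loop. In other settings, Arnold diffusion is known for infinite lattices of pendula \cite{GG}, and chaotic-like exchanges among finitely many modes are known for wave and beam equations \cite{GGMP}.

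A related problem, posed by Bourgain \cite{Bourgain}, asks for solutions with unbounded Sobolev norms. After the finite growth theorem of \cite{CKSTT}, such solutions were found for modified Schr\"odinger equations \cite{Hani}, on product spaces \cite{HPTV} and for the Szeg\H o equation \cite{GeGr}. Recent preprints of Chen treat the cubic half-wave and Schr\"odinger equations on tori \cite{Chen1,Chen2}. These results concern the transfer of energy to high frequencies. Our main theorem concerns the whole state of the infinitely many oscillators, and growth of Sobolev norms comes out of its proof.

The paper is arranged as follows. The rest of this section gives the setting, the results and the idea of the proof. Section \ref{S:spaces} introduces coordinates and norms. In section \ref{S:scatt} we study the scattering matrix and its nonlinear correction. Section \ref{S:passage} describes one passage along the loop, and section \ref{S:curves} shows that the times of successive passages can be chosen. This choice is used in section \ref{S:high} to control the high modes, and in section \ref{S:all} to reach every direction.

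\subsection{Problem setting}
Let $d\in\{2,3\}$ and $\mu>0$. On the unit sphere $S^d$ we consider real solutions of
\begin{equation}\label{NLW}
u_{tt}-\Delta u+u^5=\mu u^3 .
\end{equation}
We work with \emph{zonal} functions, that is, functions of the height only. This class is preserved by the equation. We write $\av{f}$ for the average of $f$ over the sphere, and $X^s=H^s\times H^{s-1}$.

The spatially constant solutions form an invariant plane. In this plane the origin is a degenerate saddle, with the homoclinic orbit
\[ u(t)=\sqrt\mu\,\gamma(\mu t),\qquad \gamma(t)=\sqrt{2/(t^2+t_0^2)},\quad t_0=2/\sqrt3 . \]
We denote the closure of this orbit in $X^1$ by $\Gamma$. The remaining directions at the origin are elliptic. They form the space $E^c$ of zonal pairs in $X^1$ with zero averages. The component of a solution in $E^c$ is
\[ w(t)=\big(u-\av u,\ u_t-\av{u_t}\big). \]

\subsection{Statement of results}

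\begin{thm}\label{T1}
There is $\mu_0>0$ with the following property. Let $0<\mu<\mu_0$ and $\eta>0$. Then every neighbourhood of zero in $C^\infty(S^d)$ contains a zonal polynomial $u_0$ for which the solution of \eqref{NLW} with data $(u_0,0)$ is global and smooth, and:
\begin{enumerate}[(i)]
\item The distance in $X^1$ from $(u,u_t)$ to $\Gamma$ is less than $\eta$ for all $t$, and tends to zero. For large $t$ we have $0<\|w(t)\|_{X^1}\le t^{-1/4}$.
\item Every point of the unit sphere of $E^c$ is a limit point, in norm, of $w(t)/\|w(t)\|_{X^1}$ as $t\to+\infty$.
\end{enumerate}
\end{thm}

Thus the direction of $w$ visits any given sequence of nonempty open subsets of the sphere, in the given order. For instance, each mode infinitely often holds almost all of the energy of $w$, and for each $m$ this energy is infinitely often almost equally shared by the first $m$ modes. No small value of $\mu$ is excluded, and no perturbation of the equation is needed.

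\begin{thm}\label{T2}
There is an absolute constant $s_0$ such that the solutions in theorem \ref{T1} can be chosen to satisfy, for every $s>s_0$ and all sufficiently large $t$,
\[ \|(u,u_t)(t)\|_{X^s}\ge t^{(s-s_0)/(2s_0)} . \]
\end{thm}

The solutions are even in time, so they behave in the same way as $t\to-\infty$.

We point out the limits of these statements. The diffusion concerns the direction of $w$, whose size tends to zero. The number $s_0$ is large and we do not compute it. Finally, the saddle is degenerate, whereas in \cite{GLT} it is hyperbolic. The proof uses the degeneracy and does not cover the hyperbolic case.

\subsection{Reduction to a control problem}
At zero total energy, a solution whose elliptic modes have energy $E$ goes round the loop in a time of order $E^{-1/4}$. A passage changes $E$ by approximately \eqref{g}. Hence a tiny shift in the time of one passage moves the next passage through a long interval. In effect we may choose the times $\tau_n$ in the recursion
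\[ b\longmapsto \sigma e^{i\omega\tau_n}b+\text{nonlinear terms}, \]
where $\omega=(\omega_k)$ are the elliptic frequencies. This use of long return times goes back to the work of Sitnikov and Alekseev on parabolic orbits; see \cite{Moser}.

The linear part of the recursion controls any fixed finite set of modes, by a Lie group argument of the type used in \cite{JS}. The difficulty is that $\sigma$ changes the amplitude of mode $k$ by an amount exponentially small in $k$, while the nonlinearity feeds all the modes. We deal with this by using the nonlinearity itself. Its quadratic part couples the modes $1$, $k$ and $k+1$ with strength about $1/k$, and at an isolated frequency. So control spreads from low to high modes, in the spirit of \cite{AS}. All the modes are balanced at once by a hyperbolic cosine potential, a device borrowed from \cite{Spencer}.

\section{Weighted sequence spaces and frequencies}\label{S:spaces}

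\subsection{Coordinates}
Replacing $u(t)$ by $\sqrt\mu\,u(\mu t)$ turns \eqref{NLW} into
\[ u_{tt}-\kappa^2\Delta u+V'(u)=0,\qquad V(u)=-\tfrac14u^4+\tfrac16u^6,\quad \kappa=1/\mu . \]
We work with this form, whose homoclinic orbit is $\gamma$. By the standard local theory, a solution with smooth data remains smooth, and depends smoothly on the data, as long as it is bounded.

Let $e_k$, $k\ge0$, be the zonal harmonics with $\av{e_k^2}=1$. In terms of the polar angle $\phi$, they are $\sqrt{2k+1}$ times the Legendre polynomials of $\cos\phi$ for $d=2$, and $\sin((k+1)\phi)/\sin\phi$ for $d=3$. Their frequencies are $\omega_k=\kappa\sqrt{k(k+d-1)}$, and $|e_k|\le k+1$. The number $e_{ijk}=\av{e_ie_je_k}$ vanishes unless $i+j+k$ is even and $i,j,k$ satisfy the triangle inequalities. The three-term recurrence gives $e_{1,k,k+1}\ge\sqrt3/2$.

We write $u=x+v$, with $x=\av u$ and $v=\sum_{k\ge1}v_ke_k$, and put $p=\dot x$ and $h=p^2/2+V(x)$. For large $\kappa$ we define
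\[ \Omega_k=\sqrt{\omega_k^2+V''(x)},\quad a_k=\frac{\Omega_kv_k-i\dot v_k}{\sqrt{2\Omega_k}},\quad \Theta_k=\int_0^t\Omega_k\,dt,\quad b_k=e^{-i\Theta_k}a_k, \]
and $E(b)=\sum\omega_k|b_k|^2$. The origin of time will be chosen afresh for each passage. The conserved energy is
\begin{equation}\label{energy}
H=h+\sum_k\Omega_k|b_k|^2+\av{V(x+v)-V(x)-\tfrac12V''(x)v^2}.
\end{equation}
The equations of motion are $\dot p=-V'(x)-F$, where $F=\av{V'(x+v)-V'(x)}$, and
\begin{equation}\label{beq}
\dot b=Ab+B(b)+B_3 ,
\end{equation}
where
\[ (Ab)_k=\frac{V'''(x)p}{4\Omega_k^2}e^{-2i\Theta_k}\bar b_k,\qquad B(b)_k=\frac{ie^{-i\Theta_k}}{2\sqrt{2\Omega_k}}V'''(x)\av{v^2e_k}. \]
The term $B_3$ has the same form as $B$, with $V'''(x)v^2$ replaced by $v^3$ times a polynomial in $x$ and $v$.

\subsection{Norms and constants}
We use a fixed large integer $S$ and a \emph{scale} $N$, an integer which increases along the solution. Put
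\[ \eps=N^{-S},\qquad M=2S,\qquad \|b\|_s^2=\sum_k(1+k/N)^{2s}|b_k|^2 . \]
The constants $C,c>0$, and those in $O(\cdot)$ and $\asymp$, may depend on $S$ and $\kappa$ but not on $N$. We write $Y\lesssim Z$ or $Y=\OO(Z)$ if $|Y|\le CN^jZ$ with an \emph{absolute} exponent $j$, independent of $S$ and $\kappa$.

Only finitely many such exponents occur. We first fix $S$ so large that $N^j\eps^{1/100}\le N^{-10}$ for all of them. Then we fix any sufficiently large $\kappa$. All statements are for $N$ large in terms of $S$ and $\kappa$.

\begin{lemma}\label{product}
Let $s\in\{S-1,S\}$. Then $\sup|\sum b_ke_k|\lesssim\|b\|_s$ and
\[ \Big\|\Big(\sum_{i,j}|e_{ijk}||b_i||c_j|\Big)_k\Big\|_s\lesssim\|b\|_s\|c\|_s . \]
If the terms with $i,j,k\ge1$ are divided by $\sqrt{ijk}$, their sum satisfies the same bound in the norm $\|\cdot\|_{s+1}$.
\end{lemma}
\begin{proof}
The Cauchy--Schwarz inequality gives $\sum(1+i)^2|b_i|\le CN^{5/2}\|b\|_s$, and hence the first claim. For the second, it suffices by symmetry to consider $i\le j$. A nonzero term then has $|k-j|\le i$, $k\le2j$ and $|e_{ijk}|\le i+1$. So the norm is at most $2^s\sum(i+1)(2i+1)|b_i|\,\|c\|_s$. The last claim follows since $\sqrt{ijk}\ge k/\sqrt2$.
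\end{proof}

\subsection{Three-wave frequencies}
A \emph{triad} is a product of three factors, $b_i$ or $\bar b_i$, $b_j$ or $\bar b_j$, and $b_k$ or $\bar b_k$, with $i,j,k\ge1$ and $e_{ijk}\ne0$. Along the flow $e^{i\omega\tau}b=(e^{i\omega_k\tau}b_k)$ it has a frequency $\pm\omega_i\pm\omega_j\pm\omega_k$.

\begin{lemma}\label{freq}
\begin{enumerate}[(i)]
\item The frequency of a triad is at distance at least $\kappa/6$ from zero and from all the numbers $\pm2\omega_l$.
\item The frequency $\nu_k=\omega_1+\omega_k-\omega_{k+1}$ of $b_1b_k\bar b_{k+1}$ is at distance at least $ck^{-3}$ from that of every other triad.
\end{enumerate}
\end{lemma}
\begin{proof}
The sequence $\omega_k$ is strictly concave and vanishes at $k=0$, and its increments decrease to $\kappa$. After conjugating the triad we may assume that its frequency contains at most one minus sign. The frequency is then positive.

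(i) Write $\omega_k/\kappa=k+\frac{d-1}2-\eta_k$, where $0<\eta_k\le\eta_1$. Modulo $d-1$, the frequency divided by $\kappa$ lies in $\frac{d-1}2+[-3\eta_1,\eta_1]$, while $0$ and $2\omega_l/\kappa$ lie in $[-2\eta_1,0]$. The gaps have length $\frac{d-1}2-3\eta_1$. This exceeds $1/6$, since $\eta_1=\frac32-\sqrt2$ for $d=2$ and $\eta_1=2-\sqrt3$ for $d=3$.

(ii) The $\nu_k$ increase to $\omega_1-\kappa<\kappa$, and $\nu_{k+1}-\nu_k\ge ck^{-3}$. A frequency with three plus signs exceeds $2\kappa$, and so does $\omega_i+\omega_j-\omega_l$ for $l\le i+j-2$. There remain the frequencies $\omega_i+\omega_j-\omega_{i+j}$ with $i,j\ge2$, which are at least $2\omega_2-\omega_4$ by concavity. This exceeds $\omega_1-\kappa$, because $2\sqrt6-\sqrt{20}>\sqrt2-1$ and $2\sqrt8-\sqrt{24}>\sqrt3-1$.
\end{proof}

\section{The scattering matrix}\label{S:scatt}

A superscript $0$ will mean that $(x,p)$ is replaced by $(\gamma,\dot\gamma)$. Thus
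\[ \Theta^0_k=\omega_kt\pm\delta_k/2+O(1/|t|)\ \text{ as }t\to\pm\infty,\qquad \delta_k=\int_\R(\Omega_k^0-\omega_k)\,dt . \]
Since $A^0=O(|t|^{-3})$, the variational equation $\dot b=A^0b$ has a fundamental solution $\Phi(t)$ with $\Phi(-\infty)=I$. It acts on each mode separately, and it and its inverse are bounded uniformly in $k$ and $t$. The \emph{scattering matrix} is $\sigma=\Phi(+\infty)$. Its blocks lie in $SU(1,1)$:
\[ (\sigma b)_k=\alpha_kb_k+\beta_k\bar b_k,\qquad|\alpha_k|^2-|\beta_k|^2=1 . \]
Up to rotations, $\sigma$ is the matrix used in \cite{GLT}. We put $r_k=\beta_k/\alpha_k$. If $|r_k|\le1/2$, then, with an absolute constant,
\begin{equation}\label{kick}
\log\big|(\sigma b)_k/b_k\big|=\re(r_k\bar b_k/b_k)+O(|r_k|^2).
\end{equation}

The linear solution with incoming value $b$ is $v^0=\sum(b_kf_k+\bar b_k\bar f_k)e_k/\sqrt{2\omega_k}$. Here $f_k$ is a unimodular multiple of the solution of
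\begin{equation}\label{jost}
\ddot f+(\omega^2+V''(\gamma))f=0,\qquad f\sim e^{i\omega t}\ \text{ as }t\to-\infty,
\end{equation}
for $\omega=\omega_k$. With $R=\eps^{-2/5}$, we define
\[ \mathcal C(b)=\frac16\int_{-R}^RV'''(\gamma)\av{(v^0)^3}\,dt,\qquad q(b)=\int_{-R}^R\Phi^{-1}B^0(\Phi b)\,dt=i\,\frac{\partial\mathcal C}{\partial\bar b}. \]
The last equality holds because $\Phi$ is symplectic. The cubic form $\mathcal C$ is a sum of triads, with coefficients at most $C\log R\,|e_{ijk}|/\sqrt{ijk}$. By lemma \ref{product}, $q$ is a quadratic map of norm $\OO(1)$ from $\|\cdot\|_s$ to $\|\cdot\|_{s+1}$, for $s=S-1$ and $s=S$. For $k\ge2$, the coefficient of $b_1b_k\bar b_{k+1}$ in $\mathcal C$ is
\[ c_k=\frac{e_{1,k,k+1}}{\sqrt{8\omega_1\omega_k\omega_{k+1}}}\int_{-R}^RV'''(\gamma)f_1f_k\bar f_{k+1}\,dt . \]

\subsection{Non-vanishing of the coefficients}

\begin{prop}\label{nonzero}
For every sufficiently large $\kappa$:
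\begin{enumerate}[(i)]
\item $1\le|r_k|e^{2t_0\omega_k}\le3$ for all $k\ge1$.
\item There is $k_0\ge2$ such that $|c_k|\ge c/k$ for all $k\ge k_0$ and all large $R$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) We use the classical method of rescaling near a complex singularity. The solution $f$ of \eqref{jost} is holomorphic for $|\im t|<t_0$. Its asymptotic forms at the two ends hold on every horizontal line in this strip, since $V''(\gamma)=O(|t|^{-2})$. Put $t=it_0+z/\omega$ with $\im z=-1$, and $Y_\omega(z)=e^{\omega t_0}f(t)$. Then
\[ \gamma^2=\frac{2\omega}{z(2it_0+z/\omega)},\qquad Y_\omega''+(1+\omega^{-2}V''(\gamma))Y_\omega=0 . \]
The function $\omega^{-2}V''(\gamma)=\omega^{-2}(5\gamma^4-3\gamma^2)$ is $O(|z|^{-2})$ uniformly in $\omega$, and tends to $-15/(4z^2)$ as $\omega\to\infty$. By the Volterra integral equation, $Y_\omega$ converges uniformly to the solution $Y$ of
\[ Y''+\Big(1-\frac{15}{4z^2}\Big)Y=0,\qquad Y\sim e^{iz}\ \text{ as }\re z\to-\infty . \]
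Moreover, on each half of the line $Y_\omega$ is a combination of $e^{\pm iz}$ up to a uniform error $O(1/|z|)$, and the coefficients converge to those of $Y$.

Now $Y$ is a multiple of $\sqrt z\,H_2^{(2)}(e^{i\pi}z)$, and the Hankel functions satisfy $H_2^{(2)}(e^{i\pi}z)=H_2^{(1)}(z)+2H_2^{(2)}(z)$ \cite[\S10.11]{DLMF}. So at the right end the ratio of the coefficients of $e^{-iz}$ and $e^{iz}$ in $Y$ has modulus $2$. For $Y_{\omega_k}$ this modulus is $|r_k|e^{2t_0\omega_k}$, which proves (i).

(ii) Fix $\kappa$. On each half of the real line, $f_k$ is a bounded combination of $e^{\pm i\omega_kt}$ up to $O(1/|t|)$, uniformly in $k$. By lemma \ref{freq}(i) and integration by parts, the range $|t|\ge R_0$ contributes $O(1/R_0)$ to the integral in $c_k$, uniformly in $k$ and $R$. Also $f=e^{i\omega t}+O(1/\omega)$ and $\omega_{k+1}-\omega_k\to\kappa$. Hence, as $k,R\to\infty$, the modulus of this integral tends to that of
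\[ I=\int_\R(20\gamma^3-6\gamma)f(t)e^{-i\lambda_0\omega t}\,dt,\qquad\omega=\omega_1,\quad\lambda_0=1/\sqrt d . \]
It remains to show that $I\ne0$ for large $\omega$.

We move the contour to $\im z=-1$, which gives
\[ \omega^{-1/2}e^{(1-\lambda_0)\omega t_0}I=\omega^{-3/2}\int(20\gamma^3-6\gamma)Y_\omega e^{-i\lambda_0z}\,dz . \]
The integral of the term $6\gamma$ is $O(\omega)$. For $|z|\le\omega$ this follows from $|\gamma|\le C|\omega/z|^{1/2}$. For $|z|\ge\omega$ it follows by integration by parts, using $\gamma=O(\omega/|z|)$ and $\partial_z\gamma=O(\omega/|z|^2)$. By dominated convergence, the right side therefore tends to a nonzero multiple of $\int z^{-3/2}Ye^{-i\lambda_0z}dz$.

To evaluate this, let $Q(\lambda)=\lambda\sqrt{1-\lambda^2}$, continued from $(-1,1)$ through the lower half-plane, and put
\[ \varphi(z)=\int_{-\infty}^1Q(\lambda)e^{i\lambda z}\,d\lambda,\qquad\im z<0 . \]
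From $(1-\lambda^2)Q''-\lambda Q'+4Q=0$ we get $z^2\varphi''+3z\varphi'+(z^2-3)\varphi=0$, which is the equation satisfied by $z^{-3/2}Y$. For $\re z<0$ we can turn the path to the ray $1-i[0,\infty)$. Watson's lemma then shows that $\varphi$ is asymptotic to a nonzero multiple of $z^{-3/2}e^{iz}$ as $\re z\to-\infty$. So $\varphi$ is a nonzero multiple of $z^{-3/2}Y$. By Fourier inversion, $\int\varphi e^{-i\lambda_0z}dz=2\pi Q(\lambda_0)\ne0$.
\end{proof}

By (i), the following holds for all large $\kappa$, and we assume it from now on.

\begin{cnd}\label{small}
The numbers $M\sum_k|r_k|$ and $M\sup_{k>m\ge1}|r_k/r_m|$ are less than a sufficiently small absolute constant.
\end{cnd}

\subsection{The semigroup generated by the scattering matrix}
Let $\hat\sigma=e^{i\delta}\sigma$, where $e^{i\delta}$ rotates mode $k$ through the angle $\delta_k$.

\begin{lemma}\label{group}
For every $m$, the restrictions of $\hat\sigma$ and of $e^{i\omega\tau}$, $\tau\in\R$, to the first $m$ modes generate a dense subsemigroup of $SU(1,1)^m$. In particular, its orbits in $(\C\setminus\{0\})^m$ are dense.
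\end{lemma}
\begin{proof}
The $k$th block of $e^{i\omega\tau}\hat\sigma$ has trace $2\re(e^{i(\omega_k\tau+\delta_k)}\alpha_k)$. It is elliptic outside a set of $\tau$ of density $\frac2\pi\arcsin|r_k|\le|r_k|$. By condition \ref{small}, all $m$ blocks are elliptic for some $\tau$. The positive powers of this element accumulate at its inverse. So the closure of the semigroup contains $\hat\sigma^{-1}$, and is a closed subgroup.

Its Lie algebra contains $\mathsf X=i\omega$ and $\mathsf Y=\hat\sigma\mathsf X\hat\sigma^{-1}$. The operator $\mathrm{ad}_{\mathsf X}^2$ vanishes on the complex linear part of each block, and multiplies the antilinear part of the $k$th block by $-4\omega_k^2$. These numbers are distinct. Hence the Lie algebra contains the antilinear part of each single block of $\mathsf Y$, which is nonzero since $\beta_k\ne0$. This element and its bracket with $\mathsf X$ generate the $k$th copy of $\mathfrak{su}(1,1)$.
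\end{proof}

\section{Passage along the loop}\label{S:passage}

\subsection{The homogeneous motion}
Fix a small $h_0>0$ and let $\mathcal D=\{(x,p):x>0,\ -h_0\le h\le0\}$. On $\mathcal D$ we have $|p|\le x^2$ and $|h|\le x^4$. The orbits of $\ddot x=-V'(x)$ in $\mathcal D$ with $h<0$ are periodic, with half-period $L(h)$. Let $\vartheta(x,p)\in[-L,L]$ be the time along the orbit, measured from the maximum of $x$. It is two-valued on the segment of minima, and extends smoothly from either side. Since $p\vartheta_x-V'\vartheta_p=1$,
\begin{equation}\label{inverse}
dx=p\,d\vartheta-\vartheta_p\,dh,\qquad dp=-V'\,d\vartheta+\vartheta_x\,dh .
\end{equation}

\begin{lemma}\label{ode}
On $\mathcal D$ we have $1+|\vartheta|\asymp1/x$ and $|\partial_x^i\partial_p^j\vartheta|\le Cx^{-1-i-2j}$ for $i+j\le2$. Moreover $L'(h)\asymp|h|^{-5/4}$.
\end{lemma}
\begin{proof}
By compactness and symmetry we may assume that $x<1/4$ and $p\le0$. Then
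\[ \vartheta=\vartheta_0(h)+\int_{2x}^{1/2}\frac{d\xi}{\sqrt{2(h-V(\xi))}}+\frac1x\,\vartheta_1(p/x^2,x^2). \]
Here $\vartheta_0$ is the time from the maximum to the level $1/2$, and $\vartheta_1$ is the time taken to reach $2$ by the solution of $\ddot z=z^3-x^2z^5$ with data $(1,-p/x^2)$. Both are smooth and positive on compact sets of arguments. In the integral $h-V(\xi)\asymp\xi^4$. Also $|\partial_x^i\partial_p^jh|\le Cx^{4-i-2j}$. The first two claims follow.

If $x$ is the minimum, so that $h=V(x)$, then $L=\vartheta_0(h)+I_0(x)/x$, where
\[ I_0(x)=\int_1^{1/(2x)}\Big(\frac{z^4-1}2-x^2\,\frac{z^6-1}3\Big)^{-1/2}dz . \]
The second term in the bracket is at most a quarter of the first, so $I_0\asymp1$ and $I_0'=O(1)$. Thus $dL/dx\asymp-x^{-2}$ for small $x$, while $dh/dx\asymp-x^3$.
\end{proof}

\subsection{The passage map and its derivative}
A \emph{turning state} is a smooth zonal state with $H=0$, $p=0$ and $0<x<1/4$. Let
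\[ \mathcal B_N=\{b:\ \|b\|_S\le N^6\eps,\ E(b)\ge\eps^2\}. \]

\begin{prop}\label{passage}
A solution which starts at a turning state with $a\in\mathcal B_N$ passes through one maximum of $x$ and arrives at another turning state. Put the origin of time at the maximum, let $t_-<0<t_+$ be the two turning times, and let $b^\pm=b(t_\pm)$. Then $\eps^{-1/2}\lesssim|t_\pm|\lesssim\eps^{-1/2}$, and on $[t_-,t_+]$ we have $(x,p)\in\mathcal D$ and $-h\asymp E(b^-)$. In the norm $\|\cdot\|_S$, and uniformly in $k$,
\begin{gather}
b(t)=\Phi(t)b^-+\OO(\eps^2),\qquad\Theta_k(t_\pm)=\omega_kt_\pm\pm\delta_k/2+\OO(\eps^{1/2}),\label{rough}\\
b^+=\sigma\big(b^-+q(b^-)\big)+\OO(\eps^{11/5}).\label{fine}
\end{gather}
Consider a smooth one-parameter family of such solutions. Let a prime denote the derivative in the parameter, and put $\rho=\eps^{-1}\|(b^-)'\|_{S-1}$. Then
\begin{gather}
\|(b^+)'-\sigma(b^-)'\|_{S-1}\lesssim\eps^2\rho,\qquad\big(\Theta_k(t_\pm)-\omega_kt_\pm\big)'=\OO(\eps^{1/2}\rho),\label{db}\\
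|t_\pm|'=-\chi_\pm\,E(b^\pm)'+\OO(\eps^{1/2}\rho),\label{dt}
\end{gather}
with positive numbers $\chi_\pm\gtrsim\eps^{-5/2}$.
\end{prop}
\begin{proof}
\emph{A priori bounds.} As long as $\|a\|_S\le N^7\eps$ and $E(a)\ge\eps^2/N$, formula \eqref{energy} gives $-h\asymp E(a)$. So $(x,p)\in\mathcal D$, $x\gtrsim\eps^{1/2}$, $F=\OO(x\eps^2)$, and
\begin{equation}\label{clock}
\dot\vartheta=1-F\vartheta_p=1+\OO(\eps^2x^{-2})=1+\OO(\eps).
\end{equation}
Using $\vartheta$ as time, we get $\int x^3dt\le C$ and $\int x\,dt\lesssim1$. The three terms of \eqref{beq} are bounded by $Cx^3\|b\|_S$, $\OO(x\eps^2)$ and $\OO(\eps^3)$, and the first acts on each mode separately. Gronwall's inequality gives $\|a\|_S\le CN^6\eps$, and shows that $E(a)$ changes by a bounded factor. So the assumed bounds persist until $\vartheta$ has run from $-L$ to $L$. At the two ends $x^4\asymp|h|$, which gives the size of $t_\pm$.

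\emph{Comparison with the loop.} Write $[t]=1+|t|$, so that $x\asymp[t]^{-1}$. By \eqref{clock}, $\vartheta-t=\OO(\eps^2[t]^3)$. The point $(\gamma(t),\dot\gamma(t))$ has coordinates $(\vartheta,h)=(t,0)$. Hence \eqref{inverse} and lemma \ref{ode} give
\[ x-\gamma=\OO(\eps^2[t]^3),\qquad p-\dot\gamma=\OO(\eps^2[t]^2),\qquad\Theta_k-\Theta_k^0=\OO(\eps^2[t]^3). \]
Consequently $\|A-A^0\|\lesssim\eps^2[t]$ and $\|B-B^0\|\lesssim\eps^2[t]^3$, as linear and quadratic maps respectively. The integral of $\|A-A^0\|$ over the passage is $\OO(\eps)$, and so is that of $\|A^0\|$ over its complement. This proves \eqref{rough}.

On $[-R,R]$, we replace $A,B$ by $A^0,B^0$ and drop $B_3$. The cost is $\OO(\eps^3R^2+\eps^4R^4)=\OO(\eps^{11/5})$. Variation of constants and \eqref{rough} then give
\[ \Phi(R)^{-1}b(R)=\Phi(-R)^{-1}b(-R)+q(b^-)+\OO(\eps^{11/5}). \]
For $|t|\ge R$, the phases in $A$ and $B$ have first derivatives bounded away from zero, by lemma \ref{freq}(i), and second derivatives $O(|t|^{-3})$. The amplitudes of $A$ and $B$ are $O(|t|^{-3})$ and $O(|t|^{-1})$, and their derivatives have an extra factor $1/|t|$. Also $\|\dot b\|_S\lesssim\eps|t|^{-3}+\eps^2|t|^{-1}$. We integrate each term of $Ab+B(b)$ by parts once, and sum by lemma \ref{product}. Including the integral of $B_3$, we find
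\[ b^\pm-b(\pm R)=\OO(\eps R^{-3}+\eps^2R^{-1}+\eps^{5/2})=\OO(\eps^{11/5}). \]
In the same way $\Phi(-R)=I+O(R^{-3})$ and $\Phi(R)=\sigma+O(R^{-3})$. This proves \eqref{fine}.

\emph{Derivatives.} Let $D$ be the derivative in the parameter at fixed $t$, each solution having its maximum at $t=0$. Put
\[ \rho_1=\eps^{-1}\sup_t\|Db\|_{S-1},\qquad\rho_2=\eps^{-2}\sup_t\big(x^5|D\vartheta|+|Dh|\big),\qquad\rho_3=\rho_1+\eps^{1/2}\rho_2 . \]
By \eqref{inverse},
\[ |Dx|+|D\Theta_k|\le C\eps^2x^{-3}\rho_2,\qquad|Dp|+|D\Omega_k|\le C\eps^2x^{-2}\rho_2 , \]
and so $\|Dv\|_{S-1}\lesssim\eps\rho_3$. Differentiating \eqref{energy} and \eqref{clock} gives
\begin{equation}\label{Dh}
Dh=-DE(b)+\OO(\eps^3\rho_2+x^2\eps^2\rho_1),\qquad D\dot\vartheta=\OO\big(\eps^2x^{-2}(\rho_3+\eps^2x^{-4}\rho_2)\big).
\end{equation}
Since $D\vartheta=0$ at $t=0$, it follows that $|Dh|\lesssim\eps^2\rho_3$ and $|D\vartheta|\lesssim\eps^2x^{-3}(\rho_3+\eps^2x^{-4}\rho_2)$. Therefore $\rho_2\lesssim\rho_1+\eps^{1/2}\rho_2$. We conclude that $\rho_2\lesssim\rho_1$, and that $D\vartheta$ and $D\Theta_k$ are $\OO(\eps^{1/2}\rho_1)$.

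Now $\|DA\|\lesssim\eps^2x^{-1}\rho_1$, and the derivative of the nonlinear terms of \eqref{beq} is $\OO(x\eps^2\rho_1)$. So $Db$ satisfies $\dot b=A^0b$ up to a term of integral $\OO(\eps^2\rho_1)$, and
\begin{equation}\label{Db}
Db(t)=\Phi(t)Db(t_-)+\OO(\eps^2\rho_1).
\end{equation}

At the ends we have $\vartheta=\pm L(h)$ and $\dot h=-Fp=0$. Hence
\[ \dot\vartheta\,t_\pm'+D\vartheta=\pm L'(h)\,Dh , \]
and in particular $t_\pm'=\OO(\eps^{-1/2}\rho_1)$. At the ends we also have $A=0$, so $\dot b=\OO(\eps^{5/2})$ and $(b^\pm)'=Db(t_\pm)+\OO(\eps^2\rho_1)$. Together with \eqref{Db}, this gives $\rho_1\le C\rho$ and the first part of \eqref{db}. The second part follows because $\Omega_k-\omega_k=\OO(\eps)$ at the ends. Finally, \eqref{Dh} gives $Dh=-E(b^\pm)'+\OO(\eps^3\rho)$ there. So \eqref{dt} holds with $\chi_\pm=L'(h)/\dot\vartheta$.
\end{proof}

\section{Choosing the passage times}\label{S:curves}

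Let $\ell=\eps^{-1/10}$.

\begin{defn}
An admissible curve at scale $N$ is a smooth family of turning states, parameterised by $\tau\in[0,\ell]$, whose incoming vectors satisfy
\[ b^-(\tau)\in\mathcal B_N,\qquad\|(b^-)'-i\omega b^-\|_{S-1}\le\eps^{4/3}. \]
A descendant of this curve is an admissible curve obtained by restricting to a closed subinterval, following the solutions through finitely many passages, and changing the parameter.
\end{defn}

We write $b^*=b^-(0)$. On an admissible curve,
\begin{equation}\label{circle}
\|b^-(\tau)-e^{i\omega\tau}b^*\|_{S-1}\le\eps^{6/5}.
\end{equation}
The derivative of the form \eqref{g} along this rotation is
\begin{equation}\label{gdot}
\dot{\mathfrak g}(\tau):=\frac d{d\tau}\mathfrak g(e^{i\omega\tau}b^*)=-4\sum_k\omega_k^2\im\big(\alpha_k\bar\beta_k(b_k^*)^2e^{2i\omega_k\tau}\big).
\end{equation}
Wherever it is not too small, one passage stretches a short piece of the curve into a full admissible curve.

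\begin{prop}\label{renew}
On an admissible curve, let $J$ be an interval of length at least $\eps^{1/10}/4$ on which
\[ |\dot{\mathfrak g}|\ge\eps^{21/10},\qquad\|b^-\|_S\le N^5\eps,\qquad|b_1^-|\ge N\eps . \]
Then a subinterval of $J$ gives a descendant after one passage, at scale $N$ or $N+1$ as we wish. Its parameter $\tilde\tau$ differs by a constant from the time $T$ between the two maxima of $x$. Its incoming vector is $\tilde b^-_k=e^{i\phi_k}b_k^+$, where, uniformly in $k$,
\begin{equation}\label{phases}
\phi_k=\omega_kT+\delta_k+\OO(\eps^{1/2}),\qquad\Big|\frac{d\phi_k}{d\tilde\tau}-\omega_k\Big|+\Big|\frac{d\tau}{d\tilde\tau}\Big|\lesssim\eps^{2/5}.
\end{equation}
\end{prop}
\begin{proof}
We have $b^+\in\mathcal B_N\cap\mathcal B_{N+1}$, so proposition \ref{passage} also applies to the next passage. We mark its data with a tilde. Then $T=t_+-\tilde t_-$ and $\phi_k=\Theta_k(t_+)-\tilde\Theta_k(\tilde t_-)$, and \eqref{rough} gives the first part of \eqref{phases}.

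Admissibility gives $\rho\lesssim1$. From \eqref{rough}, \eqref{db} and \eqref{circle} we get
\[ E(\tilde b^-)'=E(b^+)'=\dot{\mathfrak g}+\OO(\eps^{11/5}), \]
whose modulus is at least $\eps^{21/10}/2$. By \eqref{db},
\[ \phi_k'=\omega_kT'+\OO\big(\eps^{1/2}(1+\tilde\rho)\big). \]
Differentiating $\tilde b^-=e^{i\phi}b^+$ and using $\|\omega b^+\|_{S-1}\lesssim\eps$, we obtain $\tilde\rho\lesssim1+|T'|$. Now \eqref{dt} reads
\[ T'=-(\chi_++\tilde\chi_-)E(b^+)'+\OO\big(\eps^{1/2}(1+|T'|)\big), \]
so $|T'|\gtrsim\eps^{-2/5}$. This proves the rest of \eqref{phases}, and hence
\[ \|d\tilde b^-/d\tilde\tau-i\omega\tilde b^-\|_{S-1}\lesssim\eps^{7/5}. \]
The interval $T(J)$ has length $\gtrsim\eps^{-3/10}$. Both bounds are better than required by a power of $\eps$. Changing $N$ to $N+1$ alters $\eps$ and the norms only by bounded factors.
\end{proof}

\section{Control of the high modes}\label{S:high}

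From now on $N=N_0+K$, where $N_0$ is a fixed large integer and $K\ge(\log N_0)^2$. Then $K\ge\frac12(\log N)^2$. So $K>k_0$, and proposition \ref{nonzero} gives
\begin{equation}\label{tailbeta}
|\beta_k|\le\eps^3\quad\text{for }k>K .
\end{equation}
We shall keep the first $K$ amplitudes within a factor $N$ of the profile
\[ P_1=N^{3-S},\qquad P_2=\dots=P_K=N^{-S}. \]
To do so we use the function
\[ \Psi_K(b)=\sum_{k\le K}\psi\Big(\log\frac{|b_k|}{P_k}\Big)+U^{M/2}, \]
where
\[ \psi(l)=e^{Ml}+e^{-Ml},\qquad U=\sum_{k>K}(N_0+k)^{2S}|b_k|^2 . \]
Note that $\eps U^{1/2}\asymp\|(b_k)_{k>K}\|_S$. On a curve, $\Psi_K$ means $\Psi_K(b^-)$. The next proposition lowers the profile and brings one more mode under control.

\begin{prop}\label{stage}
Let $\Psi_K\le\Upsilon\le N^M$ on an admissible curve at scale $N$. After $n=\lceil\eps^{-21/20}\rceil$ passages it has a descendant at scale $N+1$ on which
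\[ \Psi_{K+1}\le\Upsilon+N^{M-4/3}. \]
At all these passages,
\begin{equation}\label{always}
\|b^-\|_S\le N^5\eps,\qquad|b_1^-|\ge N\eps,\qquad|b_K^-|\ge N^{-2}\eps .
\end{equation}
\end{prop}
\begin{proof}
The mode $K+1$ may vanish initially, so we raise it along an auxiliary direction. We attach to each curve a function $\zeta(\tau)$ with
\begin{equation}\label{zeta}
|\zeta|=1,\qquad|\zeta'-i\omega_{K+1}\zeta|\le\eps^{1/3},
\end{equation}
starting with $\zeta=e^{i\omega_{K+1}\tau}$. At a passage we put $\zeta^+=\zeta\alpha_{K+1}/|\alpha_{K+1}|$, and on the next curve we use $e^{i\phi_{K+1}}\zeta^+$. By \eqref{phases}, this preserves \eqref{zeta}.

For $0\le\theta\le1$ we define $\Psi(b,\zeta,\theta)$ as follows. Take $\Psi_K$, replace $N$ by $N+\theta$ in the profile, and add $y^{-M}$, where
\[ y=(N+1)^S\re(b_{K+1}\bar\zeta)+2N(1-\theta). \]
We set $\Psi=\infty$ if $y\le0$. On the first curve, at $\theta=0$, we have $y\ge N$, so $\Psi\le\Upsilon+1$. At $\theta=1$ we have $\Psi_{K+1}\le\Psi$, because $y\le(N+1)^S|b_{K+1}|$ and $U\mapsto U^{M/2}$ is superadditive. Also, $\Psi$ is unchanged by rotations of the modes, if $\zeta$ is rotated with $b_{K+1}$. So it suffices to apply the following claim $n$ times.

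\medskip
\noindent\emph{Claim. Let $\Psi(b^-,\zeta,\theta)\le2N^M$ on an admissible curve, and let $\theta_1=\theta+1/n\le1$. Then there is an interval $J$ as in proposition \ref{renew} on which}
\begin{equation}\label{claim}
\Psi(b^+,\zeta^+,\theta_1)\le\Psi(b^-,\zeta,\theta)+CN^{M-3/2}/n .
\end{equation}

The hypothesis of the claim implies \eqref{always}. All the points and segments used below lie in the region
\[ \frac1{4N}\le\frac{|b_k|}{P_k}\le4N\quad(k\le K),\qquad U\le16N^2,\qquad y\ge\frac1{4N}. \]
There the first two derivatives of $\Psi$ in $(b/\eps,\zeta,\theta)$ are $\OO(N^M)$, with $b$ measured in $\|\cdot\|_S$. At the point $(b^*,\zeta(0),\theta_1)$, let $G_k=\partial\Psi/\partial\bar b_k$. For $k\le K$, let $g_k=2\bar b_k^*G_k$; this is the value of $\psi'$ in the $k$th term. Put
\[ G=\eps\max_{k\le K+1}|G_k|,\qquad\Lambda=\max_{k\le K}|r_kg_k|,\qquad\mathcal E=\eps^{11/10}N^M . \]
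Errors $\OO(\mathcal E)$ are allowed in \eqref{claim}. This includes bounded errors, since $M=2S$ gives $\mathcal E\ge1$.

\medskip
\noindent\emph{Step 1: the change of $\theta$.} At the point just chosen,
\[ 2\re(G_{K+1}\bar\zeta)=M(N+1)^S\big(-y^{-M-1}+U^{M/2-1}(y-2N(1-\theta_1))\big). \]
Hence $y^{-M-1}\le G+CN^{M-2}y$. If $y\le N^{-1/2}$, this gives $y^{-M-1}\le G+CN^{M-5/2}$. The same bound is trivial if $y>N^{-1/2}$. The other terms of $\partial_\theta\Psi$ are bounded by $C\sum|g_k|=\OO(G)$. Therefore $\partial_\theta\Psi\le\OO(G)+CN^{M-3/2}$ at this point.

The derivative $\partial_\theta\Psi$ does not involve $U$. So \eqref{circle} and \eqref{zeta} give, on the whole curve,
\begin{equation}\label{step1}
\Psi(b^-,\zeta,\theta_1)-\Psi(b^-,\zeta,\theta)\le\OO(G/n)+CN^{M-3/2}/n+\OO(\mathcal E).
\end{equation}
In the remaining steps the last argument of $\Psi$ is $\theta_1$, and we omit it.

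\medskip
\noindent\emph{Step 2: the passage.} Let $b=b^-+q(b^-)$. By \eqref{fine}, $\Psi(b^+,\zeta^+)=\Psi(\sigma b,\zeta^+)+\OO(\mathcal E)$. We first compare $\Psi(\sigma b,\zeta^+)$ with $\Psi(b,\zeta)$. By \eqref{tailbeta}, the terms containing $U$ and $y$ differ by $\OO(\mathcal E)$.

For $k\le K$ we have $b_k=e^{i\omega_k\tau}b_k^*(1+\OO(\eps^{1/5}))$. We use \eqref{kick} and the inequality $\psi''\le M|\psi'|+2M^2$. They show that the $k$th term increases by at most
\[ g_k\re\big(r_ke^{-2i\omega_k\tau}\bar b_k^*/b_k^*\big)+\big(C_0M|r_k|+\OO(\eps^{1/5})\big)|r_k|(|g_k|+M), \]
where $C_0$ is absolute. Let $Z_2(\tau)$ be the sum over $k\le K$ of the first summands. By condition \ref{small}, the sum of the second summands is at most $\Lambda/10+C$.

Next,
\[ \Psi(b,\zeta)-\Psi(b^-,\zeta)=d_b\Psi(b^-,\zeta)\,q(b^-)+\OO(\mathcal E). \]
In our region the function $d_b\Psi\,q$ has Lipschitz constant $\OO(N^M)$ in $b$, even for the weaker norm $\|\cdot\|_{S-1}$. Only the term $U^{M/2}$ needs comment. Its derivative along $q$ is $\frac M2U^{M/2-1}dU(b)q(b)$. Since $q$ gains one derivative, $dU(b)q(b)$ has Lipschitz constant $\OO(1)$ in $\|\cdot\|_{S-1}$. For the scalar factor $U^{M/2-1}$ the weaker norm is not enough, so the Lipschitz statement is to be read with this factor frozen. We justify the freezing in lemma \ref{tail} below, which gives
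\begin{equation}\label{Uconst}
U(b^-(\tau))=U(b^*)+\OO(\eps^{1/5})
\end{equation}
on all the curves that we construct. It follows from \eqref{circle}, \eqref{zeta} and \eqref{Uconst} that, up to $\OO(\mathcal E)$, we may replace $d_b\Psi\,q$ by
\[ Z_3(\tau)=2\re\sum_je^{-i\omega_j\tau}\bar G_j\,q_j(e^{i\omega\tau}b^*). \]
Writing $Z=Z_2+Z_3$, we have shown that
\begin{equation}\label{step2}
\Psi(b^+,\zeta^+)-\Psi(b^-,\zeta)\le Z(\tau)+\Lambda/10+\OO(\mathcal E).
\end{equation}

\medskip
\noindent\emph{Step 3: the choice of $\tau$.} The function $Z$ is a real trigonometric series. By lemma \ref{product}, both $\sup|Z'|$ and the sum of the moduli of its coefficients are $\OO(\Lambda+\eps N^M)$. The frequencies of $Z_3$ are those of triads. By lemma \ref{freq}, the coefficient of $e^{2i\omega_k\tau}$ in $Z$ has modulus $|r_kg_k|/2$ for $k\le K$. For $2\le k\le K$, the coefficient of $e^{i\nu_k\tau}$ is
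\begin{equation}\label{link}
z_k=ic_k\big(b_1^*b_k^*\bar G_{k+1}-G_1b_k^*\bar b_{k+1}^*-b_1^*G_k\bar b_{k+1}^*\big).
\end{equation}
Let $\Lambda_*$ be the largest modulus among these two families, so that $\Lambda_*\ge\Lambda/2$. Then $Z$ contains a term $2\Lambda_*\cos(\nu\tau+\varphi)$. All other frequencies of $Z$ are at distance at least $cN^{-3}$ from $0$ and $\pm\nu$.

We average $Z$ over $[0,\ell]$ with the non-negative weight $1-\cos(\nu\tau+\varphi)$. This yields a point at which
\[ Z\le-\Lambda_*+\OO(\eps^{1/10})(\Lambda+\eps N^M). \]
By the bound on $Z'$, the same estimate holds on an interval $J_0$ of length $\eps^{1/10}$. On $J_0$ the right side of \eqref{step2} is at most $-\Lambda_*/2+\OO(\mathcal E)$.

\medskip
\noindent\emph{Step 4: the gain exceeds the cost.} For $k\le k_0$ we have $|g_k|\le C\Lambda$, so $|G_k/b_k^*|\lesssim\eps^{-2}\Lambda_*$. For $k_0\le k\le K$, formula \eqref{link} and proposition \ref{nonzero}(ii) give
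\[ |G_{k+1}|\le|b_{k+1}^*|\big(|G_1/b_1^*|+|G_k/b_k^*|\big)+\OO(\eps^{-2}\Lambda_*). \]
For $k<K$ we divide by $|b_{k+1}^*|$ and add the resulting inequalities, of which there are fewer than $N$. This gives $|G_k/b_k^*|\lesssim\eps^{-3}\Lambda_*$ for all $k\le K$. The case $k=K$ then bounds $G_{K+1}$, and we find $G\lesssim\Lambda_*/\eps$. So the term $\OO(G/n)$ in \eqref{step1} is $\OO(\eps^{1/20})\Lambda_*$, and is absorbed by the gain of step 3. Thus \eqref{claim} holds on $J_0$.

\medskip
\noindent\emph{Step 5: stretching.} We have $|b_1^*|\ge cN^2\eps$, and $|b_k^*|\le CN\eps$ for $k\ge2$. By \eqref{gdot}, $\dot{\mathfrak g}/|b_1^*|^2$ is $O(N^{-2})$-close in $C^1$ to a sinusoid of fixed nonzero amplitude and frequency $2\omega_1$. So either this function or its derivative is bounded away from zero on $J_0$. In both cases $|\dot{\mathfrak g}|\ge\eps^{21/10}$ on the first or the last quarter of $J_0$. We take this quarter as $J$.
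\end{proof}

It remains to justify \eqref{Uconst}. We do so by carrying one more estimate along with the curves. Call an admissible curve \emph{regular} if its defining inequality also holds in the top norm, that is,
\[ \|(b^-)'-i\omega b^-\|_S\le\eps^{4/3}. \]
On a regular curve \eqref{circle} holds in $\|\cdot\|_S$, which implies \eqref{Uconst}. From now on, and in proposition \ref{stage}, all admissible curves are understood to be regular. The next lemma allows this.

\begin{lemma}\label{tail}
In proposition \ref{renew}, if the given curve is regular then so is the descendant.
\end{lemma}
\begin{proof}
Consider any family in proposition \ref{passage}. We claim that
\begin{equation}\label{top}
\|(b^+)'-\sigma(b^-)'\|_S\lesssim\eps^2\rho,\qquad\|b^+-\sigma b^-\|_{S+1}\lesssim\eps^2 .
\end{equation}
Indeed, every term on the right of \eqref{beq} gains one derivative. For $A$, $A-A^0$ and $DA$ this is due to the factor $\Omega_k^{-2}$. For the nonlinear terms and their derivatives, half a derivative comes from the relation $v_k=(a_k+\bar a_k)/\sqrt{2\Omega_k}$, and half from the prefactor $\Omega_k^{-1/2}$; the product bound of lemma \ref{product} holds, with the same proof, for $s=S\pm\frac12$. The differences $\Phi(t_-)-I$ and $\Phi(t_+)-\sigma$ are integrals involving $A^0$, and have the same gain. So the errors in the first part of \eqref{rough} and in \eqref{Db} satisfy the same bounds in the next higher norm. The end corrections $t_\pm'\dot b(t_\pm)$ were already bounded in $\|\cdot\|_S$. This proves \eqref{top}.

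Since the $\beta_k$ decay exponentially, the commutator of $\sigma$ and $i\omega$ is bounded. On a regular curve, \eqref{top} therefore gives
\[ \|(b^+)'-i\omega b^+\|_S\lesssim\eps . \]
In the top norm the term $i\omega b^+$ cannot be treated as an error, so we include it in the new parameter. That is, we take $\tilde\tau=T+\tau+\text{const}$ in place of $T+\text{const}$. As $|T'|\gtrsim\eps^{-2/5}$, this changes $d\tilde\tau$ by a factor $1+\OO(\eps^{2/5})$. The proof of proposition \ref{renew} gives $\phi_k'-\omega_kT'=\OO(\eps^{1/2}|T'|)$, uniformly in $k$. Hence
\[ (\tilde b^-)'-i\omega(T'+1)\tilde b^-=i(\phi'-\omega T')\tilde b^-+e^{i\phi}\big((b^+)'-i\omega b^+\big) \]
has norm $\OO(\eps^{3/2}|T'|+\eps)$ in $\|\cdot\|_S$. Dividing by $T'+1$ gives the bound $\OO(\eps^{7/5})$, as required.
\end{proof}

We always use this adjusted parameter. For it, the derivative bound in \eqref{phases} remains valid for $k\le K+1$, because $\omega_k\lesssim1$ there. This is all that is needed to preserve \eqref{zeta}.

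\section{All directions are reached}\label{S:all}

Between two applications of proposition \ref{stage} we can insert a short excursion, during which the nonlinear terms are negligible.

\begin{prop}\label{excursion}
Let $W$ be a nonempty open subset of the sphere $\{E(b)=1\}$, with the norm $\sqrt E$. Let $N$ be large in terms of $W$, and let $\Psi_K\le N^{M-1/4}$ on an admissible curve at scale $N$. Then, after at most $N$ passages, the curve has a descendant at the same scale on which $\Psi_K\le N^M$. The bounds \eqref{always} hold at all these passages. At one of them, $b^-/\sqrt{E(b^-)}\in W$ for every solution of the descendant.
\end{prop}
\begin{proof}
Choose $m$ and $z\in W$ such that $z_k\ne0$ exactly when $k\le m$. Constants $C_W$ may depend on this choice, and $o(1)$ refers to $N\to\infty$. We shall use at most $500|r_m|^{-1}\log N$ passages, during which
\begin{equation}\label{lowbounds}
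|b_1^-|\ge N^2\eps/C_W,\qquad\eps/(C_WN)\le|b_k^-|\le C_WN^4\eps\quad(k\le m).
\end{equation}
We first record two consequences, which hold inductively at each passage.

\emph{The other modes stay small.} For $m<k\le K$, one passage changes $\log|b_k|$ by at most $2|r_k|+\OO(\eps)$. By condition \ref{small}, the total change is at most $(\log N)/(8M)$. By \eqref{tailbeta}, the total change of $U^{1/2}$ is $\OO(\eps)$. Hence the modes $k>m$ contribute at most $2N^{M-1/8}$ to $\Psi_K$. They satisfy $|b_k|\le N^{3/2}\eps$ and have energy $O(N^5\eps^2)$. Also \eqref{always} holds.

\emph{A passage can be made in any interval of fixed length.} Up to $O(N^3\eps^2)$, the function $\dot{\mathfrak g}$ is a trigonometric polynomial with frequencies $2\omega_1,\dots,2\omega_m$. Its coefficient vector has norm at least $N^4\eps^2/C_W$. Such polynomials form a finite-dimensional, translation-invariant space of analytic functions. By compactness, every interval of fixed length contains a subinterval of fixed length on which $|\dot{\mathfrak g}|\ge\eps^2$, once $N$ is large. So proposition \ref{renew} applies there.

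\emph{Moving the amplitudes.} Given positive targets $P_1',\dots,P_m'$, put
\[ l_k=\log(|b_k^*|/P_k'),\qquad l_*=\max_{k\le m}|l_k|,\qquad\Xi=\sum_{k\le m}l_k^2/|r_k| . \]
Suppose that $1\le l_*\le C_W$. By \eqref{kick} and \eqref{circle}, a passage at $\tau$ changes $\Xi$ by
\[ 2\sum_{k\le m}l_k\re\Big(\frac{r_k\bar b_k^*}{|r_k|b_k^*}e^{-2i\omega_k\tau}\Big)+O\Big(l_*\sum_k|r_k|\Big)+o(1), \]
with an absolute constant. Averaging as in step 3 above, we find an interval of length $1/C_W$ on which this change is at most $-1/2$.

If initially $l_*\le3$, then $\Xi\le18/|r_m|$. So we reach $l_*<1$ within $36/|r_m|$ passages. Meanwhile $l_*\le C_W$, because $\Xi$ decreases.

Now move the vector $(\log P_k')$ along a straight segment, by at most $1$ in each coordinate at a time, and repeat this procedure after each move. We start from the initial amplitudes and end at $P_k'=N^4\eps$. Fewer than $6\log N$ moves are needed. At the end, the first $m$ components of $b^*/(N^4\eps)$ lie in the compact set
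\[ \mathcal K=\{\xi\in\C^m:\ e^{-1}\le|\xi_k|\le e\}. \]

\emph{Reaching the direction.} Fix a small $\eta'>0$. By lemma \ref{group} and compactness, there is a finite list of words in the letters $\hat\sigma$ and $e^{i\omega\theta}$ such that each point of $\mathcal K$ is taken to within $\eta'$ of $z$ by one of them. For large $N$ we can follow each of these words, in the first $m$ modes, with any prescribed accuracy.

Indeed, the flow $e^{i\omega\tau}$ on these modes is almost periodic and $\ell\to\infty$. So by \eqref{circle}, a letter $e^{i\omega\theta}$ is realised by moving to another point of the current curve, uniformly in $\theta$. For a letter $\hat\sigma$, we make a passage in a short interval about the current point. By \eqref{rough} and \eqref{phases}, this applies $e^{i\omega T}\hat\sigma$ up to a small error. The factor $e^{i\omega T}$ is then undone by moving along the new curve.

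We arrive at a curve with an interval of fixed length on which the first $m$ components of $b^-/(N^4\eps)$ are within $2\eta'$ of $z$. The other components of this vector have energy $O(N^{-3})$. So $b^-/\sqrt{E(b^-)}\in W$ on the interval, if $\eta'$ is small. We make the next passage in it.

\emph{Returning.} We move the targets from the current amplitudes back to $P_1,\dots,P_m$, again in fewer than $6\log N$ moves. The first $m$ modes then contribute at most $C_W$ to $\Psi_K$, so $\Psi_K\le N^M$. The number of passages is as announced. The bounds \eqref{lowbounds} hold because the amplitudes stay within a factor $C_W$ of the two segments.
\end{proof}

\begin{proof}[Proof of theorems \ref{T1} and \ref{T2}]
\emph{The first curve.} Take $N_0$ large and $K=\lceil(\log N_0)^2\rceil$. For $\xi\in[1,2]$, consider the data
\[ u=x(\xi)+\xi\sum_{k\le K}\sqrt{2/\omega_k}\,P_ke_k,\qquad u_t=0 . \]
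For $x\ge\eps$ the equation $H=0$ reads $V(x)+\xi^2E(P)+\OO(x^2\eps^2)=0$. By the implicit function theorem it has a smooth solution $x(\xi)\asymp E(P)^{1/4}$, with $x'=O(x)$. These data are turning states, and they tend to zero in $C^\infty$ as $N_0\to\infty$.

We have $a_k=\xi P_k\sqrt{\Omega_k/\omega_k}$ for $k\le K$, and $a_k=0$ otherwise. So $\|a'\|_S\lesssim\eps$, $E(a)'\ge\eps^2$ and $\Psi_K\le CK$. Let $T=-t_-$ be the time to the first maximum. The proof of proposition \ref{renew}, with $a$ in place of $b^+$ and $\phi_k=-\Theta_k(t_-)$, gives $|T'|\gtrsim\eps^{-1/2}$ and
\[ \|db^-/dT-i\omega b^-\|_S\lesssim\eps^{3/2}. \]
So a subinterval of $[1,2]$ defines a regular admissible curve, with $\Psi_K\le N^M$.

\emph{The induction.} Let $W_1,W_2,\dots$ be a countable base of the sphere $\{E=1\}$. We apply proposition \ref{stage} repeatedly. It preserves the inequality $\Psi_K\le N^M$. If we start at scale $N_1$, then at scale $N$ we have
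\[ \Psi_K\le N_1^M+N^{M-1/3}, \]
which is eventually less than $N^{M-1/4}$. When $N$ is large enough, we apply proposition \ref{excursion} to $W_1$. We then resume the applications of proposition \ref{stage} until we can treat $W_2$, and so on.

The successive descendants correspond to nested compact intervals of $\xi$. Take a point of their intersection. Its solution makes infinitely many passages, each lasting more than a unit of time. So it exists and is smooth for all $t\ge0$, and by evenness for all $t$.

\emph{Convergence to the loop.} The time spent at scale $N$ is $\OO(\eps^{-31/20})$. Hence the scale $N$ at time $t$ satisfies $t\le N^{2S}$. By proposition \ref{passage} and \eqref{always}, we always have $(x,p)\in\mathcal D$ and
\[ 0<\|w\|_{X^1}\asymp|h|^{1/2}\le CN^{6-S}. \]
This proves theorem \ref{T1}(i), once $N_0$ is large.

\emph{Density.} By \eqref{rough}, at a maximum of $x$ we have $w=\mathcal Lb^-+o(\sqrt{E(b^-)})$. Here $\mathcal Lb=(v^0(0),\dot v^0(0))$ is a fixed isomorphism from $\{E<\infty\}$ onto $E^c$. Every nonempty open subset of the sphere contains infinitely many of the $W_j$. This proves theorem \ref{T1}(ii).

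\emph{Growth.} By \eqref{rough} and \eqref{always}, $|a_K(t)|\ge cN^{-S-2}$ at all times. For large $t$ we have $K\ge N/2$, and so
\[ \|(u,u_t)\|_{X^s}\ge c_sK^{s-1/2}|a_K|\ge c_s'N^{s-S-5/2}. \]
Since $N\ge t^{1/(2S)}$, theorem \ref{T2} follows with $s_0=S+3$. In both theorems, the spare power of $N$ absorbs the constants and the rescaling by $\mu$.
\end{proof}

\end{document}
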